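\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cV{\mathcal{V}}
\def\cY{\mathcal{Y}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\O{\mathcal{O}}
\def\fc{\mathfrak{c}}
\def\fm{\mathfrak{m}}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Birationally rigid hypersurfaces with singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
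We prove that, for every $N \ge 4$, a hypersurface of degree $N$ in $\P^N$ is birationally superrigid if each of its singular points is quadratic of rank at least $5$ or ordinary of multiplicity at most $N-3$. Both bounds are optimal. We also prove superrigidity for singularities of arbitrary type when $N > 3m(\delta+5)$, where $m$ bounds the multiplicities and $\delta$ bounds the dimension of the singular locus.
\end{abstract}

\maketitle

By the main theorem of \cite{dF13}, whose proof was completed in \cite{dF16}, smooth complex hypersurfaces of degree $N \ge 4$ in $\P^N$ are birationally superrigid. Here we give two extensions of that theorem to singular hypersurfaces. We call a variety \emph{birationally superrigid} if it is a Fano variety of Picard number one with $\Q$-factorial terminal singularities, and every birational map from it to a Mori fiber space is an isomorphism. A singular point of a hypersurface is \emph{ordinary} if its projectivized tangent cone is smooth, and is \emph{quadratic of rank $\rho$} if its tangent cone is a quadric of rank $\rho$. Ordinary points are isolated, but quadratic points need not be.

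\begin{thm}\label{t:A}
Let $X \subset \P^N$ be a complex hypersurface of degree $N \ge 4$. Suppose that every singular point of $X$ is either quadratic of rank at least $5$, or ordinary of multiplicity at most $N-3$. Then $X$ is birationally superrigid.
\end{thm}

\begin{thm}\label{t:B}
Let $m \ge 2$ and $\delta \ge 0$ be integers, and let $X \subset \P^N$ be a complex hypersurface of degree $N$, with $\dim \Sing X \le \delta$, whose points have multiplicity at most $m$. If $N > 3m(\delta+5)$, then $X$ is birationally superrigid.
\end{thm}

Neither bound in Theorem~\ref{t:A} can be relaxed, and the bound in Theorem~\ref{t:B} has the correct order of growth; examples are given in the closing remarks.

Under generality conditions on the equation of $X$, ordinary points were treated by Pukhlikov \cite{Puk02b}, and quadratic points of rank at least $5$ by Eckl and Pukhlikov \cite{EP14} (see \cite{Puk24} for lower rank). Without such conditions, ordinary points of multiplicity up to about $2\sqrt N$ are covered by \cite{dF17}. For $N \ge 251$, this was raised to $N-6$ by Liu and Zhuang \cite{LZ21} and to $N-3$ by Zhuang \cite{Zhu20b}. Isolated nodes are covered for $N \ge 6$ by \cite{dF21}, which leaves open the case of nodal quintic fourfolds. Theorem~\ref{t:A} settles that case, removes the restriction on $N$ from Zhuang's superrigidity theorem, and removes the generality conditions from the theorem of Eckl and Pukhlikov. In particular, it allows a singular locus of codimension four.

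The results closest to Theorem~\ref{t:B} are those of \cite{dF17}, where $\delta$ and an invariant of the Jacobian ideals are required to be $O(\sqrt N)$, and of \cite{LZ21}, where the singularities of the tangent cones are restricted. Theorem~\ref{t:B} makes no assumption on the type of the singularities. For instance, it applies to all isolated singularities of multiplicity less than $N/15$.

To prove Theorem~\ref{t:A}, we project the base scheme of a pencil onto a hypersurface, as is done in \cite{Puk02a,dFEM03}. In \cite{dFEM03}, the singularities created by the projection confine the method to small $N$. We avoid them by working with the ideal generated by the equations of all the projections at once. The other main ingredient is a version of Pukhlikov's multiplicity bound for surfaces that meet the singular locus (Lemma~\ref{l:surface}). Theorem~\ref{t:B} follows by combining the multiplier ideal argument of \cite{dF16,dF17,Zhu20a} with a lower bound on discrepancies (Lemma~\ref{l:jac}).

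We write $H$ for the hyperplane class, $e_Z$ for multiplicity along $Z$, and $a_E$ for log discrepancy, and we use \cite{Ful98} for intersection theory. The following facts are needed more than once.
\begin{enumerate}
\item[(F1)] On a smooth projective hypersurface of dimension at least $3$, an effective $\Q$-divisor of class $rH$ has multiplicity at most $r$ along every curve \cite[Proposition~5]{Puk02a}.
\item[(F2)] If an ideal on $\A^n$ is generated by forms of degree $e$ and has log canonical threshold $\theta$, then the non log terminal locus of its $\theta$-th power has codimension at most $\theta e$ \cite[Theorem~0.2]{dFEM03}.
\item[(F3)] For an effective pair $(Y,\Delta)$ with $Y$ a normal local complete intersection, $\mld(P;Y,\Delta)$ is lower semicontinuous in the closed point $P$. Moreover $\mld(P;Y,\Delta+Y') = \mld(P;Y',\Delta|_{Y'})$ for every normal Cartier divisor $Y' \ni P$ not contained in $\Delta$ \cite{EM04}.
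\end{enumerate}

Both proofs rely on some numbers attached to a valuation. Let $Y = (f=0) \subset \P^n$ be a normal hypersurface and $E$ a divisor over $Y$. Put $w = \val_E$, and let $\O$ be its valuation ring and $t$ a uniformizer. The free $\O$-module $\Omega$ generated by $\Omega_{\O/\C}$ and $dt/t$ gives every rational $k$-form $\omega$ a value $w(\omega)$, the largest $j$ such that $\omega \in t^j\bigwedge^k\Omega$. We have $w(dg) \ge w(g)$ for every rational function $g$. All of this extends by homogeneity to multiples of divisorial valuations. Since the characteristic is zero, the value of a form does not change when $w$ is extended to such a valuation of a larger function field.

Let $x_1,\dots,x_n$ be general affine coordinates. The submodule of $\Omega$ spanned by the $dx_i$ has elementary divisors $t^{b_2},\dots,t^{b_n}$, where
\[
b_2 \ge b_3 \ge \dots \ge b_n \ge 0.
\]
These integers do not depend on the coordinates, and the number of nonzero ones is the codimension in $Y$ of the center of $E$. By generality, $w(dx_i\wedge\dots\wedge dx_n) = b_i+\dots+b_n$, and no product of $n-i+1$ of the $dx_j$ has smaller value. If $J$ is the value of $w$ on the Jacobian ideal of $Y$, then $J = w(\partial_1 f)$, and the Poincar\'e residue gives
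\begin{equation}\label{eq:a}
a_E(Y) = b_2+\dots+b_n - J.
\end{equation}
If $g$ is algebraic over $\C(x_i,\dots,x_n)$, where $i \ge 2$, and is regarded as a function of these variables, then
\begin{equation}\label{eq:der}
w(\partial g/\partial x_j) \ge w(g) - b_i \quad\text{for } j \ge i.
\end{equation}
To see this, take the product of $dg$ with all of $dx_i,\dots,dx_n$ except $dx_j$.

Given a rational number $\rho > 0$, extend $w$ monomially to $\C(Y)(z_1,\dots,z_n)$ by $w(z_i) = \rho$. For a polynomial $g$, set
\[
v_\rho(g) := w(g(x+z)) = \min_\beta\{w(\partial^\beta g|_Y) + |\beta|\rho\}.
\]
This is a multiple of a divisorial valuation over $\P^n$. It has the same center as $w$ and does not depend on the coordinates. Putting $b_1 = \infty$ and expanding the product, we find
\begin{equation}\label{eq:tube}
w\big(d(x_i+z_i)\wedge\dots\wedge d(x_n+z_n)\big) = \sum_{j \ge i}\min\{b_j,\rho\},
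\end{equation}
and again no product of as many of the $d(x_j+z_j)$ has smaller value. For $i = 1$, the sum in \eqref{eq:tube} is the log discrepancy of $v_\rho$.

\begin{proof}[Proof of Theorem~\ref{t:A}]
If $N = 4$, then $X$ is smooth and the result is that of \cite{IM71}. So let $N \ge 5$. The singular locus has codimension at least $4$ in $X$. Hence $X$ is factorial, with class group generated by $H = -K_X$, by \cite[XI, 3.14]{SGA2}.

Consider a divisor $E$ over $X$ whose center lies in $\Sing X$. If the center consists of quadratic points, then five partial derivatives of $f$ have independent differentials at its generic point. These differentials have value at least $J$, so the span of the $dx_i$ in $\Omega/t^J\Omega$ is generated by $N-5$ elements. Therefore
\begin{equation}\label{eq:quad}
b_2,b_3,b_4,b_5 \ge J \ge 1.
\end{equation}
If the center is an ordinary point $P$ of multiplicity $m$, and $s = \val_E(P)$, then
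\begin{equation}\label{eq:ord}
b_2,\dots,b_N \ge s \quad\text{and}\quad J = (m-1)s.
\end{equation}
In both cases \eqref{eq:a} gives $a_E(X) \ge 3$, so $X$ is terminal.

Suppose that $X$ is not birationally superrigid. By the Noether--Fano inequality (see \cite{Cor00}), there is a pencil in some $|rH|$, without fixed components, whose base scheme $B = (g_1 = g_2 = 0)$ is such that $(X,cB)$ is not canonical for $c := 1/r$. We take $g_1,g_2$ general in the pencil, and set
\[
\alpha := c^2[B].
\]
This is an effective $\Q$-cycle of degree $N$, rationally equivalent to $H^2$ on $X$.

\begin{lem}\label{l:codim}
Every non-canonical center of $(X,cB)$ has codimension at least $4$ in $X$.
\end{lem}

\begin{proof}
Let $Z$ be a center of codimension at most $3$. Its generic point is smooth on $X$, so $D = (g_1 = 0)$ has multiplicity greater than $r$ along $Z$. A general threefold section of $X$ is smooth, so (F1) excludes codimension $2$.

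Assume that $Z$ has codimension $3$, and restrict to a general fourfold section $Y \subset \P^5$. Its singularities are nodes, since at a general point of a component of $\Sing X$ of codimension $4$ the kernel of the tangent quadric is the tangent space to the component. We obtain an irreducible curve $C \subset Y$ which is a non-canonical center of $(Y,cD)$, and $e_C(D) > r$.

Let $Q \in C$ be a node and $Y'$ a general hyperplane section through $Q$. By (F3) we have $\mld(Q;Y,cD) < 2$, and hence $\mld(Q;Y',cD|_{Y'}) < 1$. If a threefold node is a non-canonical center for an effective $\Q$-Cartier divisor, then that divisor has order greater than $1$ along the exceptional quadric \cite[Theorem~3.10]{Cor00}. Thus $g_1 \in \fm_{Y,Q}^{r+1}$.

We now use the residual curve of \cite{Puk02a}. For a general vector $a \in \C^6$, expand the homogeneous equation of $Y$ as
\[
f(x+za) = z\big(f_1(x) + f_2(x)z + \dots + f(a)z^{N-1}\big), \qquad x \in C.
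\]
The second factor defines a complete curve in the total space of $\O_C(1)$. Let $\Gamma$ be the normalization of one of its components. Then $z$ and $g_1(x+za)$ are sections of $\O_\Gamma(H)$ and $\O_\Gamma(rH)$. Neither is identically zero, because a general line through a general point $x \in C$ is transversal to $Y$ at $x$ and meets $D$ only at $x$.

At a zero of $z$ we have $f_1(x) = 0$. If $x$ is a smooth point of $Y$, then it is a smooth point of $C$ by the generality of $a$, and the ideal of $C$ pulls back into $(z)$ under the map $x+za$. If $x$ is a node $Q$, then $f_2(Q) \ne 0$, so $z$ and $f_1(x)$ have the same order. This is also the order of the pull-back of $\fm_{Y,Q}$ under $x$, since the partial derivatives of $f$ generate $\fm_{Y,Q}$. Hence $\fm_{Y,Q}$ pulls back into $(z)$ under $x+za$. In both cases $\ord g_1(x+za) > r\ord z$. Summing over the zeros of $z$, we contradict the equality $\deg \O_\Gamma(rH) = r\deg\O_\Gamma(H)$.
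\end{proof}

The next lemma bounds the multiplicity of $\alpha$ along surfaces. Part~(a) is essentially \cite[Proposition~5]{Puk02a}. We reprove it by a computation that can be carried through the singular points.

\begin{lem}\label{l:surface}
Let $Y \subset \P^n$ be an integral hypersurface of degree $d \ge 3$, with $n \ge 5$. Let $\beta$ be an effective $\Q$-cycle on $Y$ rationally equivalent to $H^2$, and let $S \subset Y$ be an irreducible surface.
\begin{enumerate}
\item[(a)] If $S \cap \Sing Y = \emptyset$, then $e_S(\beta) \le 1$.
\item[(b)] If $d \ge 4$, and every singular point of $Y$ lying on $S$ is quadratic of rank at least $5$ or ordinary of multiplicity at most $m$, then $e_S(\beta) \le \max\{m,\,4-4/d\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\nu = e_S(\beta)$, and let $S' \to S$ be a resolution. Consider the bundle of lines in $\O_{S'}(-H)\oplus\O_{S'}^{n+1}$, with hyperplane class $L$. We write its points as $(u:x)$, where $u,x \in \C^{n+1}$ and $u$ lies on the line corresponding to the point of $S$. The $n+1$ sections $y = x-u$ of $L$ cut out a section $\Sigma$ of the bundle, and $L|_\Sigma = H$. Let $\cY = (f(x) = 0)$, and let $\cA$ be the $n$-dimensional cycle on $\cY$ obtained by pulling back $\beta$ via $x$ and taking the closure. Then
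\[
\cA \sim L^2\cap[\cY], \qquad \cA\cdot L^n = dH^2, \qquad e_\Sigma(\cA) = \nu.
\]
Here and below, products of two divisors of $S'$ are computed on $S'$.

\emph{Step 1.} Assume first that $S \not\subset \Sing Y$. We choose $S'$ so that the Jacobian ideal of $Y$ defines a divisor $\Delta_2$ over the quadratic points, and the maximal ideals of the points of multiplicity $k \ge 3$ define a divisor $\Delta_k$. These divisors are disjoint, we may assume that their components are smooth, and $H\Delta_k = 0$ for $k \ge 3$. Set
\[
\Delta = \sum\Delta_k, \qquad H' = H-\Delta, \qquad G = (d-1)H - \sum(k-1)\Delta_k.
\]
The class $G$ defines the Gauss map of $Y$ on $S'$, so it is nef.

Blow up the copy of $\Delta$ in $\Sigma$. The exceptional divisor $F = \sum F_k$ is a $\P^{n+1}$-bundle over $\Delta$, on which $L = H$. Put $L' = L-F$, and denote strict transforms by a prime. Near a point of $\Delta_k$ with local equation $t$, we have $f \in (t,y)^k$. The intersection of $\cY'$ with the fiber of $F$, in coordinates $(t:y)$, is given by
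\[
t\lambda(y) + q(y) = 0 \quad (k=2), \qquad\qquad \varphi(tp+\bar y) = 0 \quad (k \ge 3).
\]
Here $q$ and $\varphi$ define the tangent cones, $\lambda$ is a nonzero linear form, $p$ is a nonzero vector with $\varphi(p) = 0$, and $\bar y$ is the image of $y$ in the tangent space of $\P^n$. It follows that $\cY'$ is smooth over $S'$ along $\Sigma'$, and that the normal bundle of $\Sigma'$ in $\cY'$ is the kernel of a surjection $\O(H')^{n+1} \to \O(H'+G)$.

Next blow up $\Sigma'$. The exceptional divisor is $F' = S'\times\P^n$, and the pull-backs of $L'$ and $F$ restrict to it as $H'$ and $\Delta$. The class $\eta = L'-F'$ is the pull-back of a hyperplane under the morphism defined by $y$. Let $\cA''$ be the strict transform of $\cA'$. The effective cycle $\cA''\cdot F'$ has class
\[
\nu\eta^3 + P_1\eta^2 + P_2\eta
\]
in $S'\times\P^n$, where $P_1$ is a divisor class on $S'$ and $P_2 \ge 0$. Put $\Pi = P_1+\nu H'$, and set
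\[
\kappa_k = \cA'\cdot F_k\cdot L'^{\,n-1}, \qquad u_k = \cA''\cdot F_k\cdot\eta^{n-1} \ge 0.
\]
Let $K_k$ and $U_k$ be the push-forwards to $S'$ of $\cA'\cdot F_k\cdot L'^{\,n-2}$ and $\cA''\cdot F_k\cdot\eta^{n-2}$, and let $K = \sum K_k$. The divisors $U_k$ are effective, and $KH = K_2H$. Expanding $L'^{\,j}-\eta^j$ in terms of $F' = L'-\eta$ gives
\begin{equation}\label{eq:KU}
K_k = U_k + \nu\Delta_k, \qquad \kappa_k = u_k + \Delta_k\Pi.
\end{equation}
Likewise, expanding $L^n-\eta^n$ in terms of $F+F' = L-\eta$ and using $\cA''\cdot\eta^n \ge 0$, we get
\begin{equation}\label{eq:sec}
dH^2 \ge P_2 + \sum u_k + (\Pi+K)H.
\end{equation}

\emph{Step 2.} We compute $\cA'\cdot\Sigma'$ on $\cY'$ in two ways. The projectivized normal bundle of $\Sigma'$ in $\cY'$ has class $\eta+G$ in $F'$. Inside it, the projectivized normal cone $\cA''\cdot F'$ therefore has class
\[
\nu\eta^2 + (P_1-\nu G)\eta + (P_2 - GP_1 + \nu G^2).
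\]
By \cite[Proposition~6.1]{Ful98}, the intersection number is obtained by setting the tautological class $\eta-H'$ equal to zero. Thus
\begin{equation}\label{eq:first}
\cA'\cdot\Sigma' = P_2 + \nu G^2 - (G-H')\Pi.
\end{equation}

On the other hand, $L^2\cap[\cY'] - \cA'$ is rationally equivalent to a cycle $\cV$ supported on $\cY'\cap F$. Let $C$ be a component of $\Delta_k$, and let $T_C$ be the part of $\cY'\cap F$ lying over $C$. It has class $kL'+(d-k)H$ in the $\P^{n+1}$-bundle over $C$. By the equations in Step~1, the fibers of $T_C \to C$ are integral, and their affine cones are regular in codimension $3$. So the class group of the generic fiber is generated by $L'$, by \cite[XI, 3.14]{SGA2}. We can then write
\[
\cV = \sum_C(\gamma_CL' + \epsilon_C)\cap[T_C],
\]
where $\gamma_C \in \Q$ and $\epsilon_C$ is a $\Q$-divisor on $C$. The term indexed by $C$ contributes $n_C = \gamma_CH'C + \deg\epsilon_C$ to $\cV\cdot\Sigma'$. Since $L^2$ vanishes on $F$, we have $\cA'\cdot F = \cV\cdot(L'-H)$. Moreover, $L'^{\,n+1}$ is the class of $\Sigma'$. Hence the same term contributes $k\gamma_CC$ to $K_k$, and $kn_C + (d-2k)\gamma_CHC$ to $\kappa_k$. We conclude that
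\begin{equation}\label{eq:second}
H^2 - \cA'\cdot\Sigma' = \cV\cdot\Sigma' = \sum\frac{\kappa_k}{k} - \frac{d-4}{4}KH.
\end{equation}

Note that $G-H' = (d-2)H - \sum(k-2)\Delta_k$. So \eqref{eq:KU}, \eqref{eq:first} and \eqref{eq:second} give
\[
H^2 = P_2 + \nu G^2 - (d-2)\Pi H + \sum\Big(\frac{(k-1)^2}{k}\kappa_k - (k-2)u_k\Big) - \frac{d-4}{4}KH.
\]
We add $d-2$ times \eqref{eq:sec}, and drop the nonnegative terms $(d-1)P_2$ and $(d-k)u_k$. The result is
\begin{equation}\label{eq:sum}
(d-1)^2H^2 \ge \nu G^2 + \sum\frac{(k-1)^2}{k}\kappa_k + \frac{3d-4}{4}KH.
\end{equation}

\emph{Step 3.} On $F$, the line bundle $L'+(d-2)H$ is a quotient of the pull-back of $\O((d-2)H)^{n+1}\oplus\O((d-1)H-\Delta)$. It is therefore nef, because $(d-1)H-\Delta$ agrees numerically with $G/(k-1)$ on $\Delta_k$. Intersecting it with $\cA''\cdot F_k\cdot\eta^{n-2}$, we get $u_k + \Delta_kP_1 + (d-2)U_kH \ge 0$. By \eqref{eq:KU}, this says that
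\[
\kappa_k + (d-2)K_kH \ge \frac{\nu}{k-1}\Delta_kG.
\]
Substituting in \eqref{eq:sum} and using $KH \ge \nu\Delta_2H$, we obtain
\[
(d-1)^2H^2 \ge \nu\Big(G^2 + \sum\frac{k-1}{k}\Delta_kG + \frac d4\Delta_2H\Big).
\]
The left hand side is positive and equals
\[
G^2 + \sum(k-1)\Delta_kG + (d-1)\Delta_2H.
\]
All the products appearing here are nonnegative. A comparison of coefficients proves (a), and proves (b) when $S \not\subset \Sing Y$.

\emph{Step 4.} If $S \subset \Sing Y$ in (b), then all points of $S$ are quadratic. We only blow up $\Sigma$, and use the above notation with $\Delta = 0$, so that \eqref{eq:sec} still holds. The strict transform of $\cY$ meets $F'$ in a family $T$ of quadrics of rank at least $5$, of class $2\eta+(d-2)H$. The class group of $T$ is generated by $\eta$ and divisors from $S'$. Arguing as in Step~2, we find that $\cA''\cdot F'$ has class
\[
T\cdot\big(H^2 + (\nu'\eta+D_0)(\eta-H)\big) = T\cdot(\nu'\eta^2 + D_1\eta + D_2)
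\]
for some $\Q$-divisor $D_0$ on $S'$. Here $\nu = 2\nu'$ and $\nu'H^2 + D_1H + D_2 = H^2$. Then $P_1 = 2D_1 + (d-2)\nu'H$ and $P_2 = 2D_2 + (d-2)D_1H$, and \eqref{eq:sec} reduces to $D_2 \ge 0$. Hence
\[
(d-2)(1-\nu')H^2 = P_2 + (d-4)D_2 \ge 0,
\]
which gives $\nu \le 2$.
\end{proof}

We will reach a contradiction by finding a surface along which $\alpha$ has larger multiplicity. Let $\beta$ be an effective cycle of codimension $3$ and degree $e$ in $\P^n$. If $\ell$ is a line disjoint from $\beta$, then the push-forward of $\beta$ by the projection from $\ell$ is a divisor in $\P^{n-2}$. Its equation is a form $h_\ell$ of degree $e$ on $\P^n$. The forms $h_\ell$ generate the ideal of Chow equations $\fc(\beta)$ (cf.\ \cite{Kol99}), whose zero set is the support of $\beta$. As $h_\ell(x)$ is the value of the Chow form on the plane spanned by $\ell$ and $x$, general lines suffice to generate this ideal.

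We denote by $\theta(\beta)$ the log canonical threshold of $\fc(\beta)$ on $\A^{n+1}$, and by $\theta_P(\beta) \ge \theta(\beta)$ its threshold at a point $P \in \P^n$. These are homogeneous of degree $-1$ in $\beta$, so they are defined for $\Q$-cycles. For $P$ in the support of $\beta$, let $\beta_P$ be the projectivized tangent cone. It is a cycle of codimension $3$ and degree $e_P(\beta)$ in $\P^{n-1}$.

\begin{lem}\label{l:chow}
We have $\theta_P(\beta) \ge \theta(\beta_P)$. Moreover, the set of points of $\P^n$ where $\beta$ has multiplicity at least $3/\theta(\beta)$ has dimension at least $n - e\,\theta(\beta)$, the empty set having dimension $-1$.
\end{lem}

\begin{proof}
For general $\ell$, the plane spanned by $\ell$ and $P$ meets $\beta$, and its tangent cone at $P$, only at $P$. So the initial form of $h_\ell$ at $P$ is the corresponding Chow equation of $\beta_P$. The first assertion follows by degenerating $\fc(\beta)$ to its ideal of initial forms, since thresholds are lower semicontinuous.

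By (F2) we have $\theta(\beta_P) \ge 3/e_P(\beta)$. Hence $e_P(\beta) \ge 3/\theta(\beta)$ at all points where $\theta_P(\beta) = \theta(\beta)$. These points form a set of dimension at least $n - e\,\theta(\beta)$, again by (F2).
\end{proof}

\begin{lem}\label{l:key}
Either $\theta(\alpha) < 3/4$, or $N \le 6$ and $\theta(\alpha) < 4/5$.
\end{lem}

\begin{proof}
We begin by choosing a divisor $E$ over $X$. If some non-canonical center of $(X,cB)$ is not a point of multiplicity at least $3$, we take $E$ with that center and with $a_E(X,cB) < 1$.

Otherwise, let $P$ be a non-canonical center. We argue as in \cite[Lemma~2]{dF16}. For a general hyperplane section $Y$ through $P$, the pair $(Y,cB|_Y)$ is not log canonical, by (F3). So on a fixed log resolution of $(X,B+P)$ there is a divisor $E$ that meets the strict transform of $Y$ and satisfies
\begin{equation}\label{eq:E}
a_E(X,cB+P) < 0.
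\end{equation}
Its center is $P$, since $Y$ avoids the other non-canonical centers. Its center on the blow-up of $X$ at $P$ has positive dimension, since $Y$ is general.

Let $Z$ be the center of $w = \val_E$ on $X$, and put
\[
M = c\,w(B), \qquad b = b_2, \qquad \sigma = b_3, \qquad A = b_3+\dots+b_N, \qquad R = c^2v_\sigma(\fc([B])).
\]
By \eqref{eq:a} we have $a_E(X) = b+A-J$, and by \eqref{eq:tube} the log discrepancy of $v_\sigma$ is $A+2\sigma$. A general $h_\ell$ has multiplicity $e_Z(B)$ along $Z$. Thus
\begin{equation}\label{eq:R}
\theta_P(\alpha)R \le A+2\sigma \ \text{ for } P \in Z, \qquad\text{and}\qquad R \le \sigma e_Z(\alpha).
\end{equation}

To bound $R$ from below, let $\ell$ be the center of the projection $(x_3,\dots,x_N)$. It is a general line, so $R = c^2v_\sigma(h_\ell)$. As $h_\ell$ is a polynomial in $x_3,\dots,x_N$, we get $R \ge c^2w(h_\ell)$ from \eqref{eq:der}. The scheme $B$ is Cohen--Macaulay and finite over $\P^{N-2}$. So the direct image of $\O_B$ is locally presented by a square matrix with determinant $h_\ell$, and $w(h_\ell)$ is the length of $B\times_{\P^{N-2}}\Spec\O$. In particular, $w(h_\ell)$ is at least the intersection number of $g_1$ and $g_2$, at the point $t = z_1 = z_2 = 0$, on the surface
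\[
\cC = \big(f(x_1+z_1,x_2+z_2,x_3,\dots,x_N) = 0\big) \subset \Spec\O[z_1,z_2].
\]

Let $m = e_Z(X)$. Put $s = 0$ if $m = 1$, and $s = J/(m-1)$ otherwise. This is an integer, and $b \ge s$, by \eqref{eq:quad} and \eqref{eq:ord}. Substitute $z_i = t^sz_i'$ and divide the equation of $\cC$ by $t^{ms}$. Since $w(\partial_1f) = J$, the resulting surface $\cC'$ is smooth over $\O$ at the point $Q$ given by $t = z_1' = z_2' = 0$, with local parameters $t,z_2'$. Let $r\phi$ be the order of $g_1$ and $g_2$ along the curve $(t=0)$ through $Q$. Let $R_Q$ be $c^2$ times the intersection number at $Q$ of the functions $t^{-r\phi}g_i$. We claim that
\begin{equation}\label{eq:RQ}
R_Q \ge \max\{0,\ 4(M-\phi-b+s)\}.
\end{equation}
Indeed, regarding $g_i$ as a function of $x_2,\dots,x_N$, its expansion at $Q$ is
\[
\sum_j\frac{1}{j!}\,\frac{\partial^jg_i}{\partial x_2^j}\,t^{sj}z_2'^{\,j}.
\]
By \eqref{eq:der}, the function $t^{-r\phi}g_i$ has order at least $r(M-\phi) \ge 0$ when $t$ and $z_2'$ are given weights $1$ and $b-s$. If $b = s$, this forces $\phi = M$. If $b > s$, it gives $R_Q \ge (M-\phi)^2/(b-s)$. In either case \eqref{eq:RQ} follows.

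\emph{Case $m = 1$.} Here $\phi = 0$ and $M > b+A-1$, so $R > 4(A-1)$. By Lemma~\ref{l:codim} we have $b_4,b_5 \ge 1$, and hence $A \ge \sigma+2$. Then $A+2\sigma \le 3A-4 < \frac34R$, and \eqref{eq:R} gives $\theta(\alpha) < 3/4$.

\emph{Case $m = 2$.} The equation of $\cC$ has the form $t^s\lambda(z) + q(z) + O(z^3)$, with $\lambda$ linear and $q$ quadratic. As the coordinates are general, modulo $t$ the form $q$ is nondegenerate, $\lambda$ is nonzero, and $q$ does not vanish on the kernel of $\lambda$. After completing $\O$ and extending its residue field, the Morse lemma turns the equation into $\zeta_1\zeta_2 = t^{2s}$, where $(t^s,\zeta_1,\zeta_2) = (t^s,z_1,z_2)$.

The minimal resolution of this singularity is a chain of $2s-1$ curves of self-intersection $-2$, and the special fiber of $\cC'$ is an open subset of the middle one. Let $r\phi_j$ be the order of the $g_i$ along the $j$-th curve, and put $\phi_0 = \phi_{2s} = 0$. Since $\phi_s = \phi$, we get
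\[
R \ge \sum_j(\phi_{j+1}-\phi_j)^2 + R_Q \ge \frac{2\phi^2}{s} + R_Q \ge 4\phi - 2s + R_Q.
\]
Together with \eqref{eq:RQ} and $M > b+A-s-1$, this yields $R > 4A-2s-4$.

We have $A-\sigma \ge 2s$ by \eqref{eq:quad}. If also $A-\sigma \ge 3$, then $2(A-\sigma) \ge \frac32s+3$. It follows that $A+2\sigma < \frac34R$, and so $\theta(\alpha) < 3/4$.

Otherwise $s = 1$, $A = \sigma+2$, and $Z$ has codimension $4$ in $X$. Then $R > 4\sigma+2$, so $e_Z(\alpha) > 4+2/\sigma$ by \eqref{eq:R}. Lemma~\ref{l:surface}(b) shows that $\dim Z \le 1$, that is, $N \le 6$. As $e_Z(\alpha) \le N$, we must have $\sigma \ge 2$. Hence $\theta(\alpha) < (3\sigma+2)/(4\sigma+2) \le 4/5$.

\emph{Case $m \ge 3$.} Now $Z = P$ and $s = w(P)$. The blow-up of $X$ at $P$ is smooth along its exceptional divisor $E_0$, which is a smooth hypersurface of degree $m$ in $\P^{N-1}$. Put $\mu = c\val_{E_0}(B)$. Take $c^2$ times the intersection cycle of the strict transforms of $(g_1=0)$ and $(g_2=0)$, and write it as $\tilde\alpha+V$. Here $\tilde\alpha$ is the strict transform of $\alpha$, and $V$ is an effective $\Q$-divisor on $E_0$. Define $\nu \ge \mu^2$ by $V \sim (\nu-\mu^2)H$. Intersecting with $E_0$, we see that $\alpha_P \sim \nu H^2$ on $E_0$.

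The ideal of $P$ pulls back to $(t^s,z_1,z_2)$ on $\cC$, and $\cC'$ is a chart of the blow-up of this ideal. The exceptional Cartier divisor of that blow-up is $sC$, of self-intersection $-sm$. Here $C$ is the smooth plane section of $E_0$ determined by $\ell$ and by the generic point of the center of $E$ on $E_0$, which corresponds to $Q$. In particular, $\phi = \mu s$.

The line $\ell$ misses $V$, so $V \cap C$ lies in $\cC'$. The pull-back of $\tilde\alpha$ to $\cC'$ is an effective zero-cycle, and the pull-back of $V$ is $s(V\cdot C)$. The cycle $V\cdot C$ has degree $m(\nu-\mu^2)$. Its coefficient at $Q$ is the multiplicity of $V$ along the center of $E$. That center has positive dimension, so this coefficient is at most $\nu-\mu^2$ by (F1). Adding the contributions of the exceptional divisor, of the points other than $Q$, and of $Q$, we get
\[
R \ge sm\mu^2 + s(m-1)(\nu-\mu^2) + R_Q = s\Lambda + R_Q, \qquad\text{where } \Lambda := (m-1)\nu+\mu^2.
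\]

Put $\theta = \theta_P(\alpha)$, and apply Lemma~\ref{l:chow} to the cycle $\alpha_P$, which has degree $m\nu$ in $\P^{N-1}$. Either $m\nu\,\theta(\alpha_P) \ge N-2$, or $\alpha_P$ has multiplicity at least $3/\theta(\alpha_P)$ along a surface. In the second case, $\nu\,\theta(\alpha_P) \ge 3$ by Lemma~\ref{l:surface}(a). Since $\theta \ge \theta(\alpha_P)$ and $N \ge m+3$, in both cases we have
\begin{equation}\label{eq:nu}
\theta\nu \ge 1+\frac1m.
\end{equation}

Suppose that $\theta \ge 3/4$. By \eqref{eq:E} we have $M > b+A-ms$, so \eqref{eq:RQ} gives $\theta R_Q > 3A - 3(m-1+\mu)s$. By \eqref{eq:ord} we have $A-\sigma \ge (N-3)s \ge ms$, so $A+2\sigma \le 3A-2ms$. It then follows from \eqref{eq:R} that
\[
\theta\Lambda - m + 3 - 3\mu < 0.
\]
If $\mu \le 4/3$, then by \eqref{eq:nu} the left hand side is at least $\frac34(2-\mu)^2 - \frac1m \ge 0$. If $\mu \ge 4/3$, then, as $\Lambda \ge m\mu^2$, it is at least
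\[
m\big(\tfrac34\mu^2-1\big) + 3 - 3\mu \ge \tfrac94\mu^2 - 3\mu \ge 0.
\]
This contradiction shows that $\theta(\alpha) \le \theta < 3/4$.
\end{proof}

We can now finish the proof of Theorem~\ref{t:A}. By Lemma~\ref{l:chow}, there is a subvariety $W \subset X$ with
\[
\dim W \ge N(1-\theta(\alpha)) \qquad\text{and}\qquad e_W(\alpha) \ge 3/\theta(\alpha).
\]
We bound $\theta(\alpha)$ by Lemma~\ref{l:key}.

If $N \le 6$, then $\dim W \ge 2$ and $e_W(\alpha) > 15/4$, whereas Lemma~\ref{l:surface}(b) gives the bound $10/3$. If $N = 7$, then $\dim W \ge 2$ and $e_W(\alpha) > 4$, whereas that lemma gives the bound $4$. If $N \ge 8$, then $\dim W \ge 3$ and $e_W(\alpha) > 4$. In this case $W$ contains a surface that avoids the finitely many points of $X$ of multiplicity at least $3$, and Lemma~\ref{l:surface}(b) is contradicted once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
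As before, $X$ is factorial and its class group is generated by $H$. Put
\[
n = N-\delta-2 \qquad\text{and}\qquad \epsilon = \frac{\delta+5}{N-1} = 1-\frac{n-4}{N-1},
\]
so that $m\epsilon \le 1/3$. Fix a point $P \in X$, and let $Y \subset \P^n$ be cut out on $X$ by $\delta+2$ general hyperplanes through $P$. This is a hypersurface of degree $N$ that is smooth away from $P$, and $e_P(Y) \le m$.

\begin{lem}\label{l:jac}
Let $E$ be a divisor over $Y$ with center $P$, and let $J$ be its value on the Jacobian ideal of $Y$. Then $a_E(Y) > 0$ and $J \le 3(m-1)\,a_E(Y)$.
\end{lem}

\begin{proof}
We may assume that $P$ is singular, so that $J > 0$. Let $w = \val_E$, and take general affine coordinates centered at $P$. For $k \ge 1$, let $J_k$ be the least value of $w$ on the partial derivatives of order $k$ of the equation $f$ of $Y$. By generality, $J_k = w(\partial_1^kf)$. Set
\[
s = \max_{k \ge 2}\frac{J-J_k}{k-1} \qquad\text{and}\qquad u = J+s.
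\]
Since $J_k = 0$ for $k = e_P(Y)$, we have $J \le (m-1)s$. We also have $J_k \ge u-ks$ for all $k \ge 1$, with equality for some $k \ge 2$. Let $x'$ be any point, with coordinates in a valued extension of $\C(Y)$, such that $w(x_i'-x_i) \ge s$ for all $i$. As $f(x) = 0$, Taylor's formula gives
\begin{equation}\label{eq:ball}
w(\partial^\beta f(x')) \ge u-|\beta|s \quad\text{for all } \beta.
\end{equation}

Adjoin variables $z_i$ of value $s$, as in the definition of $v_s$, and put $y_i = x_i+z_i$ for $i \ge 2$. Consider the polynomial $\partial_1f(x_1+z_1+T,y)$ in the variable $T$. The coefficient of $T^j$ has value at least $J-js$, with equality for some $j \ge 1$. So the polynomial has a root $T_0$, in a finite extension, with $w(T_0) \ge s$. Put $\xi = x_1+z_1+T_0$. Then $\partial_1f(\xi,y) = 0$, the element $\xi$ is algebraic over $\C(y)$, and \eqref{eq:ball} holds at $x' = (\xi,y)$.

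Let $b_i' = \min\{b_i,s\}$ for $i \ge 2$, and put $\sigma = b_2'$ and $b_1' = 2s-\sigma$. All these numbers are positive. By \eqref{eq:tube}, the inequality \eqref{eq:der} holds for the variables $y_i$, with $b_i'$ in place of $b_i$. We apply it to the function $f(\xi,y)$, whose derivative with respect to $y_i$ is $(\partial_if)(\xi,y)$. This gives $w((\partial_if)(\xi,y)) \ge u-\sigma$ for all $i$.

Define a valuation on the polynomial ring in $n$ variables by
\[
v(g) = \min_j\{w((\partial_1^jg)(\xi,y)) + jb_1'\}.
\]
It is centered at $P$. For $g = \partial_if$, we have just bounded the term with $j = 0$. By \eqref{eq:ball}, the terms with $j \ge 1$ are at least $u-(j+1)s+jb_1' \ge u-\sigma$. Thus the ideal $I = (\partial_1f,\dots,\partial_nf) \subset \O_{\A^n,P}$ satisfies $v(I) \ge u-\sigma > 0$.

If a polynomial $g$ has lexicographic leading monomial $x^\beta$, then $v(g) \le \sum b_i'\beta_i$. To see this, take $j = \beta_1$ in the definition of $v$, which produces a polynomial in $y_2,\dots,y_n$. Then differentiate $\beta_2$ times in $y_2$, then $\beta_3$ times in $y_3$, and so on, using \eqref{eq:der} at each step, until a nonzero constant is reached.

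It follows that the monomials with $\sum b_i'\beta_i < k(u-\sigma)$ are linearly independent modulo $I^k$. The singularity is isolated, so $I$ is primary to the maximal ideal, and its multiplicity is at most $(N-1)^n$ by Bezout's theorem. Letting $k \to \infty$, and using $b_1'b_2' \le s^2$, we get
\[
(u-\sigma)^n \le (N-1)^n\,s^2\,b_3'\cdots b_n'.
\]

We apply the inequality of arithmetic and geometric means to $s/6,s/6,b_3',\dots,b_n'$. Note that $n\,6^{-2/n} \ge n-2\log6 > n-4$, and that $b_3'+\dots+b_n' \le a_E(Y)+J-\sigma$ by \eqref{eq:a}. We obtain
\[
(1-\epsilon)(u-\sigma) \le \frac s3 + a_E(Y) + J - \sigma.
\]
Therefore
\[
a_E(Y) \ge \Big(\frac23-\epsilon\Big)s - \epsilon J \ge \Big(\frac23-m\epsilon\Big)s \ge \frac s3 \ge \frac{J}{3(m-1)}. \qedhere
\]
\end{proof}

Let $B \subset X$ be the base scheme of any pencil in $|rH|$ without fixed components, and let $c = 1/r$.

\begin{lem}\label{l:lc}
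We have $\mld(P;Y,cB|_Y) \ge 0$.
\end{lem}

\begin{proof}
A subvariety of $X$ of dimension greater than $\delta+2$ contains a surface disjoint from $\Sing X$. So Lemma~\ref{l:surface}(a) shows that, away from a closed set of dimension at most $\delta+2$, the variety $X$ is smooth and $B$ has multiplicity at most $r^2$. The pair $(X,2cB)$ is log canonical there, by \cite[Theorem~0.1]{dFEM04} applied to surface sections, as in \cite[Lemma~1]{dF16}. By Bertini's theorem, for every $\lambda < 2$ the multiplier ideal $\J = \J(Y,\lambda cB|_Y)$ defines a finite scheme.

Suppose that $c\val_E(B|_Y) > a := a_E(Y)$ for some divisor $E$ over $Y$ with center $P$. For $\lambda$ close to $2$, we have
\[
\rho := \val_E(\J) > \lambda c\val_E(B|_Y) - a > a > 0.
\]
Since $K_Y = (\delta+1)H$, Nadel's theorem gives $H^1(Y,\J(\delta+3)) = 0$. Hence the inverse image $\I \subset \O_{\P^n}$ of $\J$ is $(\delta+4)$-regular, and so it is generated by forms of degree $\delta+4$. As $\I$ defines a finite scheme, (F2) gives $\lct(\P^n,\I) \ge n/(\delta+4)$.

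On the other hand, the valuation $v_\rho$ attached to $E$ satisfies $v_\rho(\I) \ge \rho$. Its log discrepancy is at most $\rho+a+J$, by \eqref{eq:a} and \eqref{eq:tube}. Using Lemma~\ref{l:jac}, we get
\[
\frac{N-\delta-2}{\delta+4} \le 1+\frac{a+J}{\rho} < 2+\frac Ja \le 3m-1.
\]
Thus $N < 3m(\delta+4)$, contrary to our hypothesis.
\end{proof}

By Lemma~\ref{l:lc} and (F3), we have $\mld(P;X,cB) \ge \delta+2$ at every closed point $P \in X$. Let $E$ be an exceptional divisor over $X$, with center $Z$. Taking $P$ general in $Z$, we get
\[
a_E(X,cB) \ge \mld(P;X,cB) - \dim Z \ge \delta+2-\dim Z.
\]
This shows that $X$ is terminal, and that a non-canonical center of $(X,cB)$ must have dimension at least $\delta+2$. The members of the pencil would have multiplicity greater than $r$ along such a center. This is excluded by (F1), applied to the smooth section of $X$ by $\delta+1$ general hyperplanes. So $(X,cB)$ is canonical, and the theorem follows from the Noether--Fano inequality.
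\end{proof}

The following examples show how far the hypotheses of the two theorems can be weakened.

\begin{rmk}
Projection from a point of multiplicity $N-2$ has degree two. For a general hypersurface with such a point, it induces a birational involution that is not biregular (see \cite{Puk02b}). So the bound $N-3$ in Theorem~\ref{t:A} is optimal for every $N$. The weaker property of birational rigidity is proved for ordinary points of multiplicity $N-2$ in \cite{Zhu20b} when $N \ge 251$, and we do not address it for smaller $N$.

If $p$ and $q$ are general forms of degree $N-1$, then the singular points of $(x_0p+x_1q = 0) \subset \P^N$ are quadratic of rank $4$. This hypersurface is not $\Q$-factorial, and the map $(x_0:x_1)$ makes it birational to a Mori fiber space over $\P^1$. So the bound on the rank is also optimal for every $N$.
\end{rmk}

\begin{rmk}
Suppose that $3 \le m \le N \le (m-1)(\delta+1)$ and that $k := N-\delta-1 \ge 2$. For a general form $p$ of degree $N-m+1$, let
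\[
X = (x_0^{m-1}p + x_1^N+\dots+x_k^N = 0) \subset \P^N.
\]
Its singular locus is the linear space $x_0 = \dots = x_k = 0$, of dimension $\delta$, and its points have multiplicity at most $m$. The monomial valuation with weights $(N,m-1,\dots,m-1)$ along this space has log discrepancy $N+k(m-1)$ over $\P^N$. This does not exceed its value $N(m-1)$ on $X$, so $X$ is not even canonical. The hypothesis of Theorem~\ref{t:B} therefore cannot be replaced by a lower bound on $N$ of smaller order than $m\delta$. We do not claim that the constants $3$ and $5$ are optimal.
\end{rmk}

\end{document}
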